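\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\mk}{\mathfrak}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cone}{\textnormal{Cone}}
\newcommand{\QI}{\textnormal{QI}}
\newcommand{\Ad}{\textnormal{Ad}}
\newcommand{\Rexp}{\textnormal{R}_\textnormal{exp}}

\begin{document}

\title{From the cone dimension of a Lie group to its Cartan subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cornulier showed that the asymptotic cones of a triangulable Lie group $G$ have the same dimension as its largest nilpotent quotient $G/\Rexp G$. We recover the group rather than its dimension. Quasi-isometric triangulable groups have quasi-isometric Cartan subgroups. Their largest nilpotent quotients are quasi-isometric when one of the exponential radicals splits, and up to a logarithmic error in all cases.

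As an application, we classify the diagonal semidirect products $\R^n\rtimes\R^k$ up to quasi-isometry.
\end{abstract}
\maketitle

\section{Introduction}

Several nilpotent groups are attached to a connected Lie group, and one may ask which of them are visible at large scale. Every connected Lie group is quasi-isometric to a \emph{triangulable} one, that is, to a closed connected group of real upper triangular matrices \cite{Cor08}, so we keep to these. A triangulable group $G$ has a largest nilpotent quotient, whose kernel is Osin's exponential radical $\Rexp G$ \cite{Osin}. The main theorem of \cite{Cor08} computes the covering dimension of the asymptotic cones:
\begin{equation}\label{eq_cor}
\dim\Cone(G,\omega)=\dim(G/\Rexp G).
\end{equation}
So the number $\dim(G/\Rexp G)$ is a quasi-isometry invariant. Our purpose is to pass from this number to the group itself.

The natural object turns out to be slightly larger. A \emph{Cartan subgroup} of $G$ is a connected subgroup whose Lie algebra is nilpotent and equal to its normalizer. It maps onto $G/\Rexp G$.

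\begin{thm}\label{thm_main}
Let $G,G'$ be quasi-isometric triangulable groups, with Cartan subgroups $H,H'$. There is a quasi-isometry $G\to G'$ which sends every left coset of $H$ within uniformly bounded Hausdorff distance of a left coset of $H'$. The groups $H$ and $H'$, with their own Riemannian metrics, are quasi-isometric.
\end{thm}

As in \cite{Cor19}, a map $f$ between pointed metric spaces is an \emph{$O(\log)$-equivalence} if it satisfies the inequalities of a quasi-isometry with additive error $O(\log(2+|x|+|y|))$, and every point $y$ of the target is at distance $O(\log(2+|y|))$ from the image. A \emph{ray} of $G$ is a half-line spanned by a non-zero weight of the adjoint representation. The weights are linear forms on $G/[G,G]$.

\begin{cor}\label{cor_main}
Let $G,G'$ be quasi-isometric triangulable groups, and set $Q=G/\Rexp G$ and $Q'=G'/\Rexp G'$.
\begin{enumerate}
\item $Q$ and $Q'$ are $O(\log)$-equivalent.
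\item If $G\to Q$ or $G'\to Q'$ splits, then $Q$ and $Q'$ are quasi-isometric.
\item The Carnot groups associated to $Q$ and $Q'$ are isomorphic, by an isomorphism which matches the rays of $G$ with those of $G'$.
\end{enumerate}
\end{cor}

Thus every quasi-isometry invariant of nilpotent groups extends to all connected Lie groups, by evaluation on $H$. Examples are the dimension, the degree of growth, the Dehn function and the Betti numbers \cite{Sha,GK}. Formula \eqref{eq_cor} gives only $\dim Q=\dim Q'$.

The asymptotic cones cannot give all of this, since they depend on $Q$ only through its Carnot group \cite{Cor11}. They do remember that group, which sharpens \eqref{eq_cor} at the level of a single cone.

\begin{prop}\label{prop_cone}
A Carnot group has a bilipschitz embedding into $\Cone(G,\omega)$ if and only if it is isomorphic to a subgroup of the Carnot group of $G/\Rexp G$ generated by a subspace of the first layer.
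\end{prop}

\begin{rem}
Let us compare with earlier work. For symmetric spaces, Theorem \ref{thm_main} is contained in the rigidity theorems of Kleiner--Leeb \cite{KL} and Eskin--Farb \cite{EF}. Quasi-isometries were described by Eskin, Fisher and Whyte \cite{EFW} for groups of type SOL, by Peng \cite{Peng} for non-degenerate unimodular split abelian-by-abelian groups, and by Ferragut \cite{Fer} for non-unimodular horospherical products.

The strongest general result is the recent height theorem of OpenAI \cite{OAI}: if $G$ is \emph{unimodular}, every self-quasi-isometry transforms the weights affinely, up to a bounded error. For unimodular groups this is a finer control of the weights than ours. Without unimodularity it is false, already for the hyperbolic plane, whose isometries do not preserve the cosets of $H$ either. We take from \cite{OAI}, which follows Shalom \cite{Sha}, the idea of attaching slopes to invariant measures on a space of quasi-isometries. We do not use its results, and we replace its volume comparisons by arguments which need no unimodularity.
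\end{rem}

The proof has three steps. Let $U$ be the largest linear subspace of the convex cone generated by the weights. The main point is that, in the directions of $U$, slopes are bounded \emph{independently of the quasi-isometry constants}. We first prove this for measures with a large invariance group (Section \ref{sec_cycle}), by a quantitative use of the mechanism behind \eqref{eq_cor}. We then remove the extra invariance (Section \ref{sec_remove}). Since slopes can be composed and inverted, they are isometries. In the last step this yields a Morse lemma for Cartan subgroups (Section \ref{sec_morse}).

Cornulier conjectures that quasi-isometric triangulable groups are isomorphic \cite[Conjecture 19.113]{Cor18}. We do not settle this, but we obtain the following case.

\begin{thm}\label{thm_diag}
Two quasi-isometric groups of the form $\R^n\rtimes\R^k$, with actions diagonalizable over $\R$, are isomorphic.
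\end{thm}

For the unimodular case see \cite{Peng}, for the negatively curved case \cite{Xie}, and for further families \cite{GP} and the work of Bourdon and R\'emy discussed there. The following point is left open.

\begin{que}
Can the logarithmic error in Corollary \ref{cor_main} be removed when neither exponential radical splits?
\end{que}

\section{Flats in the asymptotic cone}\label{sec_flats}

Throughout, $G$ and $G'$ are quasi-isometric triangulable groups, and objects attached to $G'$ carry a prime. Lie groups have left-invariant Riemannian metrics, and Gothic letters denote Lie algebras. Set
$$E=\Rexp G,\qquad W=E\cap H,\qquad Q=G/E,\qquad V=G/[G,G],$$
with projections $p:G\to Q$ and $\pi:G\to V$. Let $r$ be the nilpotency class of $E$.

We recall some standard facts \cite[\S4.D]{CT}. We have $G=EH$. The algebra $\mk e$ is graded by the generalized weight spaces $\mk e_\alpha$ of $\mk h$, where $\alpha\in V^*$. It is generated by those with $\alpha\ne0$, and $\mk e_0=\mk w$. An element $h\in H$ acts on $\mk e_\alpha$ as $e^{\alpha(h)}$ times a unipotent map, of norm polynomial in the intrinsic length $|h|_H$. For a ray $\rho$, let $E_\rho=\exp\bigoplus_{\alpha\in\rho}\mk e_\alpha$. For any ordering of the rays, the product map
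\begin{equation}\label{eq_prod}
\Big(\prod_\rho E_\rho\Big)\times W\to E
\end{equation}
is polynomial with polynomial inverse, as one sees along the lower central series. By \cite{Osin} and \cite[\S5]{Cor08}, up to multiplicative and additive constants,
\begin{equation}\label{eq_length}
|e|_G\simeq\log(1+\|\log e\|),\qquad |p(h)|\preceq|h|_G\preceq|p(h)|+\log(1+|h|_H)
\end{equation}
for $e\in E$ and $h\in H$.

Fix a non-principal ultrafilter $\omega$ and scales $R_n\to\infty$. Limits in $n$ are taken along $\omega$. Let $X$ and $Q_\infty$ be the corresponding cones of $G$ and $Q$. The latter is the Carnot group of $Q$, with first layer $V$ \cite{Pan83}. We still write $p,\pi$ for the induced maps.

Let $\K$ be Robinson's field, used for cones of semisimple groups in \cite{KT}. It consists of the real sequences with $\log^+|x_n|=O(R_n)$, modulo those whose degree
$$\deg x=\lim R_n^{-1}\log|x_n|$$
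is $-\infty$. The degree is ultrametric, and $\K$ is spherically complete: pairwise intersecting balls have a common point \cite{Lux}. For $e\in E(\K)$ and $q\in Q_\infty$, let $e_\alpha$ be the components of $\log e$, and set
$$\|e\|_q=\max_\alpha\big(\deg e_\alpha-\alpha(q)\big)^+.$$

A point of $X$ is represented by a sequence $(e_nh_n)$ with $|h_n|_H=O(R_n)$. We write it $[e,q]$, where $e\in E(\K)$ and $q\in Q_\infty$ are defined by $(e_n)$ and $(p(h_n))$. From \eqref{eq_length} we get, as in \cite{Cor11}, the following estimate up to multiplicative constants:
\begin{equation}\label{eq_dist}
d([e,q],[e_1,q_1])\asymp d(q,q_1)+\|e^{-1}e_1\|_q.
\end{equation}
The Campbell--Hausdorff formula gives, for any number of factors,
\begin{equation}\label{eq_ultra}
\|e_1\cdots e_m\|_q\le r\max_i\|e_i\|_q.
\end{equation}
Applying this to fine chains, we see that every connected $Y\subset X$ satisfies
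\begin{equation}\label{eq_light}
\operatorname{diam}Y\le C\operatorname{diam}p(Y).
\end{equation}
In particular the fibers of $p$ are totally disconnected.

The sets $F_e=\{[e,q]:q\in Q_\infty\}$ are called \emph{flats}, and $F=F_1$. They are bilipschitz copies of $Q_\infty$, permuted transitively by $E(\K)$.

\begin{proof}[Proof of Proposition \ref{prop_cone}]
A subgroup as in the statement embeds into $F$. Conversely, let $i$ be a bilipschitz embedding of a Carnot group with dilations $\delta_t$. By Pansu's theorem \cite{Pan89}, $p\circ i$ has at some point $x$ a differential, which is a graded homomorphism. Suppose that its kernel is non-trivial, so that it contains an arc $J$. Then $i(x\delta_tJ)$ has diameter $\asymp t$, while its projection has diameter $o(t)$. This contradicts \eqref{eq_light}.
\end{proof}

\begin{lem}\label{lem_inter}
The flat $F_e$ lies in a bounded neighbourhood of $F$ if and only if $e\in W(\K)$. If $F\cap F_e$ is a half-space $\{\lambda\ge t\}$, with $\lambda\in V^*\smallsetminus\{0\}$, then $\rho=\R_{>0}\lambda$ is a ray and $F_e=F_u$ for some $u\in E_\rho(\K)$. Moreover $\deg u_{c\lambda}=ct$ for some weight $c\lambda\in\rho$.
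\end{lem}
\begin{proof}
The first assertion follows from \eqref{eq_dist}. The intersection is defined by the inequalities $\deg e_\alpha\le\alpha(q)$. If it is a half-space, then $\deg e_0\le0$, and $e_\alpha=0$ for $\alpha\notin\rho\cup\{0\}$. So $e=u\exp(e_0)$ with $u\in E_\rho(\K)$, and $F_e=F_u$. One of the inequalities for $u$ must define the half-space.
\end{proof}

\begin{lem}\label{lem_shadow}
Let $Y\subset X$ and $\eps\ge0$. Suppose that for every weight $\beta$ and every $\eps'>\eps$, any two points $x,y\in Y$ are joined by an $\eps'$-chain in $Y$ on which $\beta\le\max(\beta(x),\beta(y))+\eps'$. Then there is $e$ such that $d(y,[e,p(y)])\le C\eps$ for all $y\in Y$, where $C$ depends only on $G$.

In particular, the image of a continuous section of $p$ is a flat, and a path whose projection to $V$ is $\eps$-close to an affine map is $O(\eps)$-close to a flat.
\end{lem}
\begin{proof}
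We argue by induction on $\dim E$. Let $Z\subset E$ be a connected one-dimensional normal subgroup of $G$, of weight $\beta$. By the result for $G/Z$, after a translation every $y\in Y$ is $O(\eps)$-close to a point $[z_y,p(y)]$ with $z_y\in Z(\K)=\K$. Along a chain, \eqref{eq_dist} and the ultrametric inequality give
$$\deg(z_x-z_y)\le\max(\beta(x),\beta(y))+C\eps.$$
So the balls $\{z:\deg(z-z_y)\le\beta(y)+C\eps\}$ meet pairwise. Take for $e$ a common point.
\end{proof}

\begin{lem}\label{lem_top}~
\begin{enumerate}
\item Let $f:N_1\to N_2$ be a continuous map between simply connected nilpotent Lie groups with proper left-invariant metrics. Suppose that $d(f(x),f(y))\to\infty$ when $d(x,y)\to\infty$. Then $\dim N_1\le\dim N_2$. In case of equality, $f$ has odd degree, hence is onto.
\item Let $d=\dim Q$, and let $h:\R^d\times[0,1]\to X$ be continuous. Suppose that $p\circ h$ is proper and $p\circ h_0$ has non-zero degree. Then the images of $h_0$ and $h_1$ have a common point above every $q\in Q_\infty$.
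\end{enumerate}
\end{lem}
\begin{proof}
(1) In exponential coordinates, $f(x)-f(-tx)$ does not vanish for $x$ on a large sphere and $t\in[0,1]$. This is a homotopy from $f-f(0)$ to an odd map, so Borsuk's theorem applies.

(2) By the Leray--Schauder continuation principle, the compact set $(p\circ h)^{-1}(q)$ contains a connected set meeting both ends. On this set $h$ is constant, by \eqref{eq_light}.
\end{proof}

Let $\Phi:X\to X'$ be a bilipschitz homeomorphism and $L:V\to V'$ a linear map. We say that $\Phi$ has \emph{slope $L$} on a flat if $\pi'\Phi-L\pi$ is constant on it.

\begin{lem}\label{lem_homeo}~
\begin{enumerate}
\item If $\alpha'$ is a weight of $G'$, then $\alpha'(\Phi[e,q])$ depends only on $e$ and $\pi(q)$.
\item If $\Phi$ has slope $L$ on $F_e$, then $L$ is induced by a graded isomorphism $\hat L:Q_\infty\to Q'_\infty$. Moreover $q\mapsto p'\Phi[e,q]$ is a left translate of $\hat L$, and $\Phi(F_e)$ is a flat.
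\item Let $1\neq u\in E_\rho(\K)$. Suppose that $\Phi[g,q]=[e,\hat Lq]$ for all $q$, and that $\Phi$ has slope $L$ on $F_{gu}$. Then $\rho'=\rho\circ L^{-1}$ is a ray, and $\Phi[gu,q]=[eu',\hat Lq]$ for some $u'\in E'_{\rho'}(\K)$. If $u=(\exp(e^{R_n}y))$ with $y\in\mk e_\alpha$, there are a weight $\alpha'$ and $c>0$ such that
$$\alpha'\circ L=c\alpha\quad\text{and}\quad\deg u'_{\alpha'}=c.$$
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $k\in[Q_\infty,Q_\infty]$. The map $[e,q]\mapsto[e,qk]$ is a well-defined homeomorphism, isotopic to the identity with bounded displacement. The same holds for its conjugate $h$ under $\Phi$. By Lemma \ref{lem_top}(2), every flat of $X'$ is contained in its image under $h$, and likewise under $h^{-1}$. So $h$ preserves every flat. In a flat, each half-space $\{\alpha'\ge t\}$ is the intersection with another flat. Hence $h$ preserves $\alpha'$.

(2) Put $f(q)=p'\Phi[e,q]$. A Lipschitz curve in $Q'_\infty$ is determined by its origin and its projection to $V'$. So $f(q\exp v)=f(q)\exp(Lv)$ for $v\in V$, and $f$ is a translate of a graded homomorphism. The kernel of the latter is connected, hence trivial by \eqref{eq_light}. The dimensions agree by \eqref{eq_cor}, so $f$ is bijective. Thus $\Phi(F_e)$ is the image of a continuous section, and Lemma \ref{lem_shadow} applies.

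(3) The flats $F_g$ and $F_{gu}$ meet in a half-space, which is $\{\alpha\ge1\}$ in the last case. Apply (2), and then Lemma \ref{lem_inter} to their images.
\end{proof}

\section{Slopes}\label{sec_slopes}

A large-scale Lipschitz map between triangulable groups is at bounded distance from a Lipschitz map, with controlled constants: extend it over a triangulation of bounded geometry. So we call \emph{$\Lambda$-quasi-isometry} a $\Lambda$-Lipschitz map $\phi:G\to G'$ with $\Lambda$-dense image such that $d(\phi x,\phi y)\ge d(x,y)/\Lambda-\Lambda$. A sequence of such maps, with $\Lambda$ fixed and $|\phi_n(1)|=O(R_n)$, induces a bilipschitz homeomorphism $X\to X'$, which we call a \emph{cone map}. Cone maps can be composed and inverted.

Let $\QI_\Lambda$ be the compact space of $\Lambda$-quasi-isometries with $\phi(1)=1$. The group $G$ acts on it on the right, by $(\phi\cdot g)(x)=\phi(g)^{-1}\phi(gx)$. A \emph{measure} is a probability measure $\mu$ on some $\QI_\Lambda$, and $\mu g$ is its translate. Set $m_\mu(g)=\int\pi'\phi(g)\,d\mu$. Then
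$$m_\mu(gg_1)=m_\mu(g)+m_{\mu g}(g_1).$$
On a subgroup preserving $\mu$, the map $m_\mu$ is a homomorphism. By \eqref{eq_length}, it kills the elements of $E$ in that subgroup. So if $\mu$ is $H$-invariant, then $m_\mu=L_\mu\pi$ on $H$ for a linear map $L_\mu:V\to V'$, called the \emph{slope} of $\mu$. It is a continuous affine function of $\mu$, so bounds for slopes need only be checked on ergodic measures.

In this section, $Z\subset E$ is a connected subgroup normalized by $H$.

\begin{lem}\label{lem_ergodic}~
\begin{enumerate}
\item Let $v\in\mk h$, and let $\mu$ be invariant under $Z$ and $\exp\R v$. Then
$$\lambda_v(\phi)=\lim_{t\to\pm\infty}t^{-1}\pi'\phi(\exp tv)$$
exists almost everywhere and is essentially $Z$-invariant.
\item Let $\mu$ be $ZH$-ergodic, and let $z^1,\dots,z^l\in Z(\K)$. There are sets $\mathcal A_n$ with $\mu(\mathcal A_n)\to1$, such that the cone map of every sequence $\phi_n\in\mathcal A_n$ has slope $L_\mu$ on each $F_{z^i}$.
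\end{enumerate}
\end{lem}
\begin{proof}
(1) By Birkhoff's theorem, the two limits exist and agree almost everywhere. Invariance is Mautner's argument. Replacing $\phi$ by $\phi\cdot g$ changes $\pi'\phi(\exp tv)$ by $O(1+|\exp(-tv)g\exp(tv)|)$. If $g\in\exp\mk e_\alpha$, this is $o(|t|)$ in at least one direction of time.

(2) The same quantity is $o(|t|)$ for $g\in H$, because $H$ is nilpotent. So $\lambda_v$ is almost everywhere equal to $L_\mu\pi(v)$. Every $h\in H$ is a product of boundedly many elements $\exp(tv)$, with $v$ in a fixed basis and $t=O(1+|h|_H)$ \cite{Gui}. Therefore
$$\int|\pi'\phi(h)-L_\mu\pi(h)|\,d\mu=o(|h|_H).$$
Since $H$ is doubling and $\phi$ is Lipschitz, the supremum of the integrand over $|h|_H\le jR_n$ is $o(R_n)$ in probability, for each $j$. The same holds for $\phi\cdot z^i_n$, which has the same law. A diagonal choice in $j$ gives $\mathcal A_n$.
\end{proof}

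\begin{lem}\label{lem_average}~
\begin{enumerate}
\item If $\mu$ is invariant under $Z$ and $\exp\R v$, where $v\in\mk h$, then $m_\mu(\exp v)=L_\nu\pi(v)$ for some $ZH$-invariant $\nu$.
\item Let $Z$ be normal of codimension one in $Z_1=Z\exp\R x\subset E$. Suppose that $H$ normalizes $Z_1$, and acts on $\mk z_1/\mk z$ with weight $\beta$. Write $x_t=\exp tx$. If $\mu$ is $ZH$-invariant, there is a $Z_1H$-invariant $\nu$ with
$$L_\nu=L_\mu-\beta(\cdot)w,$$
where $w$ is a limit point of $m_\mu(x_{e^R})/R$ as $R\to\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Take a chain of connected subgroups $\exp\R v=H_0\lhd H_1\lhd\dots\lhd H$. Suppose that $\mu$ is $ZH_j$-invariant. Then so is $\mu h$ for $h\in H_{j+1}$, and $m_{\mu h}(k)=m_\mu(hkh^{-1})$ for $k\in H_j$. This is a bounded polynomial function of $h$, hence a constant. By amenability, the closed convex hull of $\mu H_{j+1}$ contains an $H_{j+1}$-invariant measure. We iterate.

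(2) For $h\in H$ we have $\mu x_th=\mu x_{te^{-\beta(h)}}$. Hence every limit point $\nu$ of $\frac1R\int_0^R\mu x_{e^\tau}\,d\tau$ is $ZH$-invariant. It is also $x_s$-invariant, because normalized $dt/t$ on $[1,e^R]$ is asymptotically invariant under translations. Put $f(\tau)=m_\mu(x_{e^\tau})$. Then
$$m_{\mu x_{e^\tau}}(h)=m_\mu(h)+f(\tau-\beta(h))-f(\tau).$$
If $\beta=0$ we are done. Otherwise this shows that $f$ is large-scale Lipschitz, and averaging over $\tau$ gives the formula.
\end{proof}

Recall that $U\subset V^*$ is the largest subspace of the convex cone generated by the weights. Being the smallest face of this cone, it is positively spanned by the weights it contains, and some $\zeta\in U^\perp$ is positive on all other weights. So $E=T\rtimes N$, where
$$\mk t=\bigoplus_{\alpha\notin U}\mk e_\alpha,\qquad\mk n=\bigoplus_{\alpha\in U}\mk e_\alpha.$$
Set $A=V/U^\perp$, with projection $\bar\pi:G\to A$. For the moment we use on $A$ the norm $\max|\alpha(\cdot)|$, where $\alpha$ ranges over the weights in $U$.

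\begin{lem}\label{lem_U}
Every slope $L_\mu$ induces a linear map $\bar L_\mu:A\to A'$, and $\dim A=\dim A'$. If $\mu$ is $NH$-ergodic, then $L_\mu$ matches the rays in $U$ with the rays in $U'$.
\end{lem}
\begin{proof}
Let $\mu$ be $NH$-ergodic. By Lemmas \ref{lem_ergodic} and \ref{lem_homeo}, $L_\mu$ is invertible and carries the rays in $U$ to rays. These positively span a subspace, so they lie in $U'$. Such measures exist by amenability, also from $G'$ to $G$. So the dimensions and the numbers of rays agree, and $L_\mu(U^\perp)=U'^\perp$.

If $\mu$ is only $H$-invariant, apply Lemma \ref{lem_average}(2) along a flag in $N$ of normal subgroups of $NH$. This makes $\mu$ invariant under $NH$ without changing $L_\mu$ on $U^\perp$.
\end{proof}

Let $M_Z\in[0,\infty]$ be the supremum of $\|\bar L_\mu\|$ over all $\Lambda$ and all $ZH$-invariant measures on $\QI_\Lambda$. The next two sections show that $M_{\{1\}}$ is finite. There, $C$ denotes constants independent of $\Lambda$ and $\mu$, while $O(1)$ and $o(\cdot)$ may depend on $\Lambda$.

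\section{Filling a cycle made of flats}\label{sec_cycle}

\begin{prop}\label{prop_generic}
$M_N$ is finite.
\end{prop}

For SOL the idea is as follows. A quadrilateral of size $R$ bounds a disc of area $e^{CR}$. Its image is a quadrilateral of size $cR$, where $c$ is the slope. A level curve of the height in the image disc joins two sides and has length $e^{CR}$, so $c$ is bounded.

To build cycles when $E$ is not abelian we need the following lemma. It is an instance of localization in nilpotent group rings \cite{Smi}.

\begin{lem}\label{lem_ore}
Let $\Gamma$ be a free nilpotent group on $u_1,\dots,u_m$. There is an element $z=\sum z_\gamma\gamma$ of $\bigcap_i\Z\Gamma(u_i-1)$ with non-zero image in $\Z[\Gamma^{\rm ab}]$.
\end{lem}
\begin{proof}
The ring $\mathcal R=\Z\Gamma$ is noetherian. The set $\mathcal T$ of elements with non-zero image is multiplicative. Call a module \emph{torsion} if each of its elements is killed by an element of $\mathcal T$. We must show that $\bigoplus_i\mathcal R/\mathcal R(u_i-1)$ is torsion. Its module of $[\Gamma,\Gamma]$-coinvariants is killed by $\prod(u_i-1)$.

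By induction along a central series with cyclic factors, it suffices to prove the following. Let $M$ be a finitely generated module, let $c\in[\Gamma,\Gamma]$ act centrally on $M$, and put $t=c-1$. If $M/tM$ is torsion, so is $M$.

Indeed, every $M/t^nM$ is then torsion. Let $x\in M$. The kernels of the powers of $t$ on $M/\mathcal Rx$ stabilize, so $\mathcal Rx\cap t^nM\subset t\mathcal Rx$ for large $n$. Hence $sx=tax$ for some $s\in\mathcal T$ and $a\in\mathcal R$. Then $s-ta\in\mathcal T$ kills $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_generic}]
Let $\mu$ be $NH$-ergodic, with slope $L$. Choose a weight $\alpha_\rho$ on each ray, in both groups. For $\rho\subset U$, write $\alpha'_{\rho'}\circ L=c_\rho\alpha_\rho$. We have to bound the numbers $c_\rho$.

\smallskip
\emph{Reduction to a block.} Link two rays of $U$ if they occur in a common minimal linearly dependent family of the $\alpha_\rho$. Call \emph{blocks} the classes of the equivalence relation generated. The spans of the blocks form a direct sum decomposition of $U$, and $L$ matches blocks with blocks. A minimal dependent family satisfies a unique relation up to scaling. So within a block, the ratios $c_\rho/c_\sigma$ lie in a fixed finite set. It therefore suffices to bound one $c_\rho$ in each block.

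Fix a block, with span $U_0$, and put $U_0'=U_0\circ L^{-1}$. Choose a minimal family of rays $\rho_1,\dots,\rho_m$ positively spanning $U_0$. Choose $H$-eigenvectors $y_i\in\mk e$ of weights $\alpha_i\in\rho_i$, as deep as possible in the lower central series of $\mk e$. Let $\mk s$ be the subalgebra they generate.

Then $[\mk s,\mk s]$ has no weight in any $\rho_i$. Indeed, a bracket of the $y_j$ with such a weight involves $y_i$, by minimality. It is an eigenvector deeper than $y_i$, so it vanishes.

\smallskip
\emph{The image flats.} Take $\Gamma$ of class $r$ and $z$ as in Lemma \ref{lem_ore}. Map $\Gamma$ to $N(\K)$ by $u_i\mapsto(\exp(e^{R_n}y_i))$, and write $(\gamma_n)$ for the image of $\gamma$. By Lemma \ref{lem_ergodic}, there is a cone map $\Phi=(\phi_n)$, with $\phi_n\in\QI_\Lambda$, which has slope $L$ on each of the finitely many flats used below. Lemma \ref{lem_homeo}(3), applied letter by letter, gives
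$$\Phi[\gamma,q]=[e^\gamma,\hat Lq]\qquad(\gamma\in\operatorname{supp}z).$$

Suppose that $\gamma,\delta\in\operatorname{supp}z$ differ in $\Gamma^{\rm ab}$, and decompose $\gamma^{-1}\delta$ by \eqref{eq_prod}. The factors lie in $\exp\mk s(\K)$. By the choice of the $y_i$, the factor on some $\rho_i$ is $(\exp(je^{R_n}y_i))$ with $j\neq0$. Apply Lemma \ref{lem_homeo}(3) to the factors on the rays, and the first assertion of Lemma \ref{lem_inter} to the factor in $W$. We obtain
\begin{equation}\label{eq_sep}
(e^\gamma)^{-1}e^\delta=\Big(\prod_{\rho'\subset U_0'}u'_{\rho'}\Big)w',\qquad \deg\|\log u'_{\rho_i'}\|\ge c_{\rho_i}/C,
\end{equation}
with $u'_{\rho'}\in E'_{\rho'}(\K)$ and $w'\in W'(\K)$.

\smallskip
\emph{The cycle.} Let $A_0=V/U_0^\perp$, of dimension $k$, and let $\iota:A_0\to\mk h$ be a linear section. The polytope $B=\{a\in A_0:\alpha_i(a)\le1\text{ for all }i\}$ is compact. For $a\in B$, let $\Gamma_a$ be generated by the $u_i$ with $\alpha_i(a)=1$. Let $P$ be the simplex with vertex set $\operatorname{supp}z$. Let $\Sigma\subset P\times B$ be the polyhedron of pairs $(x,a)$ such that $x$ lies in a face whose vertices belong to a single left coset of $\Gamma_a$.

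Over the interior of $B$, the set $\Sigma$ is the disjoint union of the sheets $\{\gamma\}\times B$. Collapsing these faces to points, for each $a$, glues the sheets along their boundaries. In the quotient, $\sum z_\gamma\,\{\gamma\}\times B$ is a cycle, because $z$ sums to zero on each coset $\gamma\langle u_i\rangle$. The fibers of the collapse are simplices. So by the Vietoris--Begle theorem, $\Sigma$ carries a $k$-cycle with multiplicity $z_\gamma$ on the sheet of $\gamma$.

Extend $\gamma\mapsto\gamma_n$ to a map $\eta_n:P\to N$, by ordering the vertices and coning successively along left translates of one-parameter subgroups. Set
$$\sigma_n(x,a)=\eta_n(x)\exp(R_n\iota a).$$
This map $P\times B\to G$ is $e^{CR_n}$-Lipschitz. Coning commutes with automorphisms and left translations, and conjugation by $\exp(-R_n\iota a)$ sends each generator $u_i$ of $\Gamma_a$ to $\exp y_i$. Hence for $(x,a)\in\Sigma$, the point $\sigma_n(x,a)$ is at bounded distance from $\sigma_n(\gamma,a)$, where $\gamma$ is a vertex of the smallest face containing $x$.

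Let $\pi_0':G'\to A_0'=V'/U_0'^\perp$ be the projection, and put $f_n=R_n^{-1}\pi_0'\phi_n\sigma_n$. On $\Sigma$, the maps $f_n$ converge uniformly to $(x,a)\mapsto L_0a$, where $L_0:A_0\to A_0'$ is the isomorphism induced by $L$. So $Y_n=f_n^{-1}(0)$ meets $\Sigma$ only near the points $(\gamma,0)$, and $f_n$ has the same local degree $\pm1$ on all sheets.

We claim that some component of $Y_n$ meets two sheets $\gamma,\delta$ which differ in $\Gamma^{\rm ab}$. Choose a fiber of $\Gamma\to\Gamma^{\rm ab}$ on which $\sum z_\gamma\neq0$. If the claim fails, $Y_n$ is a disjoint union of compact sets $Y^1,Y^2$, where $Y^1$ contains the zeros on the sheets of this fiber and $Y^2$ contains those on the other sheets. By excision, the pull-back under $f_n$ of the orientation class at $0$ is a sum of classes supported on $Y^1$ and on $Y^2$. The first takes the value $\pm\sum z_\gamma\ne0$ on our cycle. This is absurd, since $P\times B$ is contractible.

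\smallskip
\emph{Conclusion.} We may assume that $\gamma,\delta$ do not depend on $n$. Cover $P\times B$ by cubes of side $e^{-CR_n}$ and follow that component. Its image gives a chain in $G'$, to which we add $o(R_n)$ steps at both ends. We get a chain from $e^\gamma_n$ to $e_n^\delta$, with $l\le e^{CR_n}$ bounded steps, along which all forms of $U_0'$ are $o(R_n)$.

Write the steps as $s_jh_j$, with $s_j\in E'$ and $h_j\in H'$ bounded. Put $k_j=h_1\cdots h_j$. Then
$$(e_n^\gamma)^{-1}e_n^\delta=\Big(\prod_{j=1}^lk_{j-1}s_jk_{j-1}^{-1}\Big)k_l,\qquad\text{so }k_l\in W'.$$
We now work modulo the ideal generated by the $\mk e'_\alpha$ with $\alpha\notin U_0'$. This ideal has no non-zero weight in $U_0'$, because weight spaces from distinct blocks commute. In the quotient, the logarithm of each $k_{j-1}s_jk_{j-1}^{-1}$ has norm at most $l^Ce^{o(R_n)}$. So the coordinates of the product have degree at most $C$. By \eqref{eq_prod} and \eqref{eq_sep}, $c_{\rho_i}\le C$.
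\end{proof}

\section{Removing the invariance}\label{sec_remove}

\begin{thm}\label{thm_bounded}
$M_Z$ is finite for every connected subgroup $Z\subset N$ which is normal in $NH$, and in particular for $Z=\{1\}$.
\end{thm}

We argue by downward induction on $\dim Z$, starting from Proposition \ref{prop_generic}. Let $Z\ne N$. Choose $Z_1=Z\exp\R x\subset N$, normal in $NH$ and of one more dimension. Then $x_t=\exp tx$ is central in $N/Z$. Let $\beta$ be the weight of $\mk z_1/\mk z$. If $\beta=0$, Lemma \ref{lem_average}(2) gives $M_Z\le M_{Z_1}$. So assume $\beta\neq0$.

For $g\in G'$, let $\ell(g)=\log\max(\|\Ad g\|,\|\Ad g^{-1}\|)$, where the norms are taken on $\mk g'/\mk t'$. This function is symmetric and subadditive, and $|\bar\pi'(g)|\le\ell(g)\le C|g|$. Fix $\Lambda$, and put
$$\ell_\mu(g)=\int\ell(\phi(g))\,d\mu,\qquad\ell^*(g)=\sup_\mu\ell_\mu(g),$$
where $\mu$ ranges over the $Z$-invariant measures on $\QI_\Lambda$. We have $\ell_\mu(gg_1)\le\ell_\mu(g)+\ell_{\mu g}(g_1)$. Hence $\ell^*$ is subadditive on $NH$. It is also symmetric.

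\begin{lem}\label{lem_cheap}
Let $y\in\mk n_\gamma$, with $\gamma\notin\R_{\ge0}\beta$. Then $\ell^*(\exp(e^Ry))\le CR+O(1)$ for $R\ge0$.
\end{lem}
\begin{proof}
Choose $v\in\mk h$ with $\gamma(v)=2$ and $\beta(v)<0$. Put $a_t=\exp tv$, $u=\exp(e^Ry)$ and $b=M_{Z_1}|\bar\pi v|+1$.

\smallskip
\emph{Step 1: for some $S>0$, every $Z_1$-invariant $\nu$ satisfies $\ell_\nu(a_S)<bS$.} Otherwise take a counterexample $\nu_S$ for each $S$, and a limit point $\nu$ of $\frac1S\int_0^S\nu_Sa_t\,dt$. It is invariant under $Z_1$ and $a_t$. By subadditivity, $\ell_\nu(a_t)\ge bt$ for all $t>0$.

The Lyapunov exponents of a triangular cocycle are read on the diagonal. So $\ell(\phi(a_t))/t$ tends almost everywhere to the norm of $\lambda_v(\phi)$ in $A'$. Thus, for some weight $\alpha'\in U'$ and some sign, the set $\{\pm\alpha'(\lambda_v)\ge b\}$ has positive measure. It is invariant, by Lemma \ref{lem_ergodic}(1). Applying Lemma \ref{lem_average}(1) to the normalized restriction of $\nu$ contradicts the definition of $M_{Z_1}$.

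\smallskip
\emph{Step 2.} For $Z$-invariant $\mu$ and $j\ge1$, put $\mu^j=\int_0^1\mu x_{js}\,ds$. Then
$$\mu^ja_t=\int_0^1(\mu a_t)\,x_{jse^{-t\beta(v)}}\,ds.$$
As $t\to\infty$, this approaches the set of $Z_1$-invariant measures, uniformly in $\mu$ and $j$. Cutting $[0,R]$ into intervals of length $S$, we get $\ell_{\mu^j}(a_R)\le bR+O(1)$. Now $a_R^{-1}ua_R$ is bounded, and $\mu^ju=(\mu u)^j$. Hence
$$\ell_{\mu^j}(u)\le\ell_{\mu^j}(a_R)+\ell_{(\mu u)^j}(a_R)+O(1)\le2bR+O(1),$$
and likewise for $u^{-1}$.

\smallskip
\emph{Step 3.} Let $s\in[0,1]$ and $u_j=x_{js}ux_{js}^{-1}$. Define $w_0=u$ and $w_{i+1}=w_ix_sw_i^{-1}x_s^{-1}$. By induction, $w_i$ is $u$ times a fixed word of length $2^i-1$ in $u_1^{\pm1},\dots,u_i^{\pm1}$. By nilpotency $w_r=1$. So $u^{-1}$ is a fixed word in $u_1^{\pm1},\dots,u_r^{\pm1}$.

Modulo $Z$, each prefix of this word is a power $u^k$ independent of $s$. Therefore $\ell_\mu(u^{-1})$ is at most a sum of $2^r-1$ terms $\ell_{\mu u^kx_{js}}(u^{\pm1})+O(1)$, with $j\ge1$. Average over $s$ and apply Step 2.
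\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm_bounded}]
Let $\mk m$ be the ideal of $\mk n$ generated by the spaces $\mk n_\gamma$ with $\gamma\notin\R_{\ge0}\beta$.

Suppose first that $\mk m\subset\mk z$. Let $\mu$ be $ZH$-ergodic, with slope $L$. Take such a $\gamma$, a non-zero $y\in\mk n_\gamma$, and $u_n=\exp(e^{R_n}y)$. By Lemma \ref{lem_ergodic}, Lemma \ref{lem_cheap} and Markov's inequality, some cone map $(\phi_n)$ has slope $L$ on $F$ and $F_u$, and satisfies $\ell(\phi_n(u_n))\le CR_n$ for large $n$.

Lemma \ref{lem_homeo}(3) gives $u'$ and a weight $\gamma'$ with $\gamma'\circ L=c\gamma$ and $\deg u'_{\gamma'}=c$. By Lemma \ref{lem_U}, $\gamma'\in U'$. We have $\ell(u_n')=\ell(\phi_n(u_n))+o(R_n)$. On $\mk g'/\mk t'$, the operator $\operatorname{ad}(\log u_n')$ is a polynomial in $\Ad\,u_n'$, and its restriction to $\mk h'$ determines $\log u'_n$ linearly. So $c\le C$. These weights $\gamma$ span $U$, because $-\beta$ is a non-negative combination of weights in $U$. Hence the weights $\gamma'$ span $U'$, and $\|\bar L\|\le C$.

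Suppose now that $\mk m\not\subset\mk z$. In $\mk n/\mk z$, consider the last non-zero term of the series $\mk m,[\mk n,\mk m],[\mk n,[\mk n,\mk m]],\dots$ Choose an $H$-eigenvector $\xi$ in it. Then $Z_2=Z\exp\R\xi$ is normal in $NH$. Moreover $\xi$ is a sum of central brackets $[n_1,[\dots,[n_k,y]]]$ lying in that term, with $y$ as in Lemma \ref{lem_cheap}.

Modulo $Z$, the element $\exp(e^R\xi)$ is the product of the corresponding group commutators of the $\exp n_i$ and $\exp(e^Ry)$. By Lemma \ref{lem_cheap}, for $Z$-invariant $\mu$ the norm of $m_\mu(\exp(e^R\xi))$ in $A'$ is at most $CR+O(1)$. Lemma \ref{lem_average}(2) now gives $M_Z\le M_{Z_2}+C$.
\end{proof}

\section{A Morse lemma for Cartan subgroups}\label{sec_morse}

\begin{lem}\label{lem_isom}
There are Euclidean norms on $A$ and $A'$ such that every cone map $\Phi$, in either direction, satisfies
$$|\bar\pi'\Phi x-\bar\pi'\Phi y|\le|\bar\pi x-\bar\pi y|$$
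whenever $x,y$ lie in a common flat.
\end{lem}
\begin{proof}
Let $\Phi=(\phi_n)$ and $x=(g_n)$. By Lemma \ref{lem_homeo}(1), we can assume $y=(g_n\exp R_nv)$ with $v\in\mk h$. The limit of the uniform measures on the orbit segments $\phi_n\cdot g_n\exp([0,R_n]v)$ is invariant under $\exp\R v$. By Lemma \ref{lem_average}(1), there is an $H$-invariant $\nu$ with
\begin{equation}\label{eq_mean}
\bar\pi'\Phi y-\bar\pi'\Phi x=\bar L_\nu(\bar\pi y-\bar\pi x).
\end{equation}

Let $\mathcal S(G,G')$ be the set of slopes on $F$ of cone maps, at the scales $R_n=n$, which send $F$ onto $F'$. Its elements can be composed and inverted. It contains the slopes of all $H$-ergodic measures, by Lemmas \ref{lem_ergodic} and \ref{lem_homeo}(2). By \eqref{eq_mean} and Theorem \ref{thm_bounded}, the group $\mathcal S(G,G)$ acts on $A$ as a bounded group. So it preserves a Euclidean norm. Transport this norm to $A'$ by an element of $\mathcal S(G,G')$. All ergodic slopes, in both directions, then induce isometries. Hence $\|\bar L_\nu\|\le1$ in \eqref{eq_mean}.
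\end{proof}

Let $a\in A$ act on $\mk n_\alpha$ by the scalar $e^{\alpha(a)}$, and let $\bar X$ be the cone of $N\rtimes A$. Section \ref{sec_flats} applies to this group. We denote the flats of $\bar X$ by $\bar F_n$. There is a Lipschitz surjection
$$\mathrm{pr}:X\to\bar X,\qquad[e,q]\mapsto[e\bmod T,\bar\pi q].$$

\begin{lem}\label{lem_descent}
Every cone map $\Phi$ induces a bilipschitz homeomorphism $\bar\Phi:\bar X\to\bar X'$. For every Lipschitz curve $\gamma$ in $\bar X$, the projections of $\gamma$ to $A$ and of $\bar\Phi\gamma$ to $A'$ have the same speed almost everywhere.
\end{lem}
\begin{proof}
Two points with the same image in $\bar X$ can be written $[e,q]$ and $[et,q_1]$, with $t\in T(\K)$ and $\bar\pi q=\bar\pi q_1=a$. The connected sets $F_e\cap\bar\pi^{-1}(a)$ and $F_{et}\cap\bar\pi^{-1}(a)$ meet, far in the direction $\zeta$. On their union $\bar\pi'\Phi$ is constant, by Lemma \ref{lem_isom}. So $\mathrm{pr}'\Phi$ is constant there, by \eqref{eq_light}. This defines $\bar\Phi$.

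By \eqref{eq_dist}, any two points of $\bar X$ have preimages at comparable distance. So $\bar\Phi$ is Lipschitz, and likewise its inverse.

If $\bar\pi\gamma$ is differentiable at $t$, then $\gamma([t,t+\delta])$ is $o(\delta)$-close to a flat, by Lemma \ref{lem_shadow}. So $\bar\Phi$ does not increase the speed, by Lemma \ref{lem_isom}. Neither does its inverse.
\end{proof}

\begin{prop}\label{prop_liouville}
If a cone map $\Phi$ sends $F$ into a bounded neighbourhood of $F'$, then $\Phi(F)=F'_w$ for some $w\in W'(\K)$.
\end{prop}
\begin{proof}
We first treat the directions of $U$. Define $f:A\to A'$ by $f(a)=\bar\pi'\bar\Phi[1,a]$, and define $g:A'\to A$ similarly from $\bar\Phi^{-1}$. Both are $1$-Lipschitz, and $gf$ is at bounded distance from the identity. So $|f(a)-f(b)|\ge|a-b|-D$ for some $D$.

Take a line $l(t)=[1,a+tv]$ with $|v|=1$. Put $\gamma=\bar\Phi l$ and $\theta=\bar\pi'\gamma$. On every bounded interval, some unit vector $v'$ satisfies $\int(1-\langle\dot\theta,v'\rangle)\le D$. The integrand is non-negative, so by compactness a single $v'$ works on $\R$. Thus $\dot\theta-v'$ is square integrable. It follows that $\theta(t+s)-\theta(t)\to sv'$ as $t\to\pm\infty$, locally uniformly in $s$.

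Fix $s$, and let $\tau$ be the left translation of $\bar X'$ by $sv'$. We claim that
\begin{equation}\label{eq_asympt}
d(\tau\gamma(t),\gamma(t+s))\to0\qquad(t\to\pm\infty).
\end{equation}
Fix a large $S$. By Lemma \ref{lem_shadow}, there is $e=e(t)$ such that $\gamma(t+\sigma)$ is $o(1)$-close to $[e,\theta(t)+\sigma v']$ for $|\sigma|\le S$. Since $\gamma$ stays near $\bar F'$, for large $|t|$ we have
$$\deg e_\alpha-\alpha(\theta(t))\le D_1-S|\alpha(v')|,$$
with $D_1$ independent of $S$. Let $n=\exp\sum_{\alpha(v')=0}e_\alpha$. Each Campbell--Hausdorff term of $\log(n^{-1}e)$ involves some $e_\alpha$ with $\alpha(v')\ne0$. So, for $S$ large enough, $[e,b]=[n,b]$ at $b=\theta(t)$ and at $b=\theta(t)+sv'$. As $\tau[n,b]=[n,b+sv']$, this proves \eqref{eq_asympt}.

By Lemma \ref{lem_descent}, the curve $\eta=\bar\Phi^{-1}\tau\gamma$ has a $1$-Lipschitz projection to $A$. By \eqref{eq_asympt}, it is asymptotic to $l(t+s)$ at both ends. This forces $\bar\pi\eta(t)=a+(t+s)v$. So $\eta$ lies in a flat $\bar F_e$, by Lemma \ref{lem_shadow}. The convex function $t\mapsto\|e\|_{a+tv}$ tends to $0$ at both ends, so it vanishes. Hence $\eta(t)=l(t+s)$, that is, $\tau\gamma(t)=\gamma(t+s)$. Therefore $\theta$ is a line of unit speed, and $f$ is an isometry.

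It follows that $\bar\Phi(\bar F)$ is the image of a continuous section, hence a flat. By Lemma \ref{lem_inter}, it is $\bar F'_w$ with $w\in W'(\K)$. Translating by $w^{-1}$, we can assume that $\Phi(F)$ is contained in
$$Y=\{[t,q]:t\in T'(\K),\ q\in Q'_\infty\}.$$

On $Y$, the semiflow $[t,q]\mapsto[t,q\exp s\zeta']$, $s\ge0$, is well defined and continuous, since it decreases $\|t\|_q$. It pushes $\Phi(F)$ into $F'$ in bounded time. The map $p'\Phi:F\to Q'_\infty$ is a continuous quasi-isometric embedding, so it has odd degree by Lemma \ref{lem_top}(1). Lemma \ref{lem_top}(2) then gives $F'\subset\Phi(F)$. By invariance of domain, the closed set $\Phi^{-1}(F')$ is open in $F$. So $\Phi(F)=F'$.
\end{proof}

\begin{cor}\label{cor_morse}
For every $\Lambda$ there are $\eps,D>0$ with the following property. Let $\phi$ be a $\Lambda$-quasi-isometry and $R>0$. If $d(\phi(h),H')\le\eps R$ for all $h\in H$ with $|h|_H\le R$, then $d(\phi(1),H')\le D$.
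\end{cor}
\begin{proof}
Otherwise there are $\phi_n$ and $r_n$ such that $\delta_n(h)=d(\phi_n(h),H')$ is at most $r_n/n$ for $|h|_H\le r_n$, while $\delta_n(1)\ge n$. Let $h_n$ maximize $\delta_n(h)-2|h|_H/n$ on this ball, and take $R_n=\delta_n(h_n)\ge n$ as scales. Then $|h_n|_H\le r_n/2$ and $nR_n\le r_n$. Hence
$$\delta_n(h_nh)\le R_n+2|h|_H/n\qquad(|h|_H\le nR_n/2).$$
Translate by $h_n$ in the source, and by elements of $H'$ in the target. We get a cone map $\Phi$ sending $F$ into the closed $1$-neighbourhood of the limit $\mathcal H$ of $H'$, and sending the base point to distance exactly $1$ from $\mathcal H$.

Now $\mathcal H=\bigcup_{w\in W'(\K)}F'_w$. Since $F$ is connected, \eqref{eq_dist} and \eqref{eq_ultra} show that $\Phi(F)$ stays within bounded distance of a single $F'_w$, and so of $F'$. Proposition \ref{prop_liouville} gives $\Phi(F)\subset\mathcal H$, a contradiction.
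\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\nu$ be a $G$-ergodic measure on some $\QI_\Lambda$. By Lemmas \ref{lem_ergodic}(2) and \ref{lem_homeo}(2), with probability tending to $1$ as $R\to\infty$, the map $\phi$ sends the $2R$-ball of $H$ into the $\eps R$-neighbourhood of a coset of $H'$. By Corollary \ref{cor_morse}, it then sends the $R$-ball into the closed $D$-neighbourhood of that coset.

The last condition is closed in $\phi$, and becomes stronger as $R$ grows. So it holds for all $R$ and all $\psi$ in the support of $\nu$. By compactness, $\psi(H)$ lies in the $D$-neighbourhood of a coset of $H'$. The support is $G$-invariant, so the same is true of every $\psi(gH)$.

Thus $\psi|_{gH}$ is at bounded distance from a translate of a continuous coarse embedding $\chi:H\to H'$, with uniform constants. By Lemma \ref{lem_top}(1), $\dim H\le\dim H'$. By symmetry the dimensions are equal, so $\chi$ is onto. This bounds the Hausdorff distance. Finally, a coarse equivalence between geodesic spaces is a quasi-isometry.
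\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
The map $\chi$ is a quasi-isometry both for the intrinsic metrics and for those induced from $G$ and $G'$. Let $\sigma:Q\to H$ be a section with $|\sigma(q)|_H\preceq|q|$, and put $f=p'\chi\sigma$. By \eqref{eq_length}, $d(f(x),f(y))$ and $d(x,y)$ are comparable up to an additive error $O(\log(2+d_H(\sigma x,\sigma y)))$. The map built in the same way from a quasi-inverse of $\chi$ inverts $f$ up to a logarithmic error. This proves (1).

Suppose that $\mk g=\mk e\rtimes\mk q$. The generalized zero weight space of $\mk q$ is a Cartan subalgebra containing $\mk q$, and we take it as $\mk h$. Then $\sigma$ can be chosen to be a homomorphism, so the error is $O(\log(2+d(x,y)))$ and is absorbed. Thus $f$ is a quasi-isometric embedding. It is onto by Lemma \ref{lem_top}(1). This proves (2).

For (3), Lemmas \ref{lem_ergodic} and \ref{lem_homeo} show that $L_\nu$ is induced by an isomorphism of Carnot groups and sends rays injectively to rays. By symmetry, the numbers of rays agree.
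\end{proof}

\section{Diagonal semidirect products}\label{sec_diag}

\begin{proof}[Proof of Theorem \ref{thm_diag}]
Absorbing the zero weight space into the acting group, we write $G=E\rtimes V$, with $H=V$ and $E=\prod_\rho E_\rho$, and likewise for $G'$. Keep $\nu$ as above, and put $L=L_\nu$. Fix weights on the rays, with $\alpha'_{\rho'}\circ L=c_\rho\alpha_\rho$.

For $\psi\in\operatorname{supp}\nu$, let $b(e)H'$ be the coset close to $\psi(eH)$. Distinct cosets are at infinite Hausdorff distance. So $b:E\to E'$ is well defined and injective, and $b(e)$ depends continuously on $\psi$.

Let $e_1-e\in E_\rho$, and let $v\in V$ be a rational vector with $\alpha_\rho(v)>0$. The path $\psi(e\exp tv)$, $t\ge0$, stays close to both $b(e)H'$ and $b(e_1)H'$. For almost every $\psi$, its projection to $V'$ is $tLv+o(t)$. So every weight occurring in $b(e_1)-b(e)$ is non-negative on all these vectors $Lv$. This means that $b(e_1)-b(e)\in E'_{\rho'}$. By continuity, this holds on all of $\operatorname{supp}\nu$. Hence $b$ is a product of maps $b_\rho:E_\rho\to E'_{\rho'}$.

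For $x\in E_\rho$, let $\tau(x)=\max_ss^{-1}\log\|x_{s\alpha_\rho}\|$. For $e_1-e\in E_\rho\smallsetminus\{0\}$, the distance from $ea$ to $e_1H$ is coarsely comparable to $(\tau(e_1-e)-\alpha_\rho(a))^+$. So $\psi$ sends the hyperplane $\{\alpha_\rho=\tau(e_1-e)\}$ of $eH$ within bounded Hausdorff distance of the hyperplane $\{\alpha'_{\rho'}=\tau'(b(e_1)-b(e))\}$ of $b(e)H'$. Therefore
\begin{equation}\label{eq_height}
\alpha'_{\rho'}\psi(ea)=\varphi_\rho(e_\rho,\alpha_\rho(a))+O(1),
\end{equation}
where $\varphi_\rho(x,t)=\tau'(b_\rho y-b_\rho x)+O(1)$ for every $y$ with $\tau(y-x)=t$.

Thus $\psi$ induces a large-scale Lipschitz, coarsely surjective map from the quotient $S_\rho=E_\rho\rtimes(V/\ker\alpha_\rho)$ to $S'_{\rho'}$. It is uniformly proper. Indeed, lift two points of $S_\rho$ to hyperplanes in cosets differing only in $E_\rho$. If their images in $S'_{\rho'}$ are close, so are the image hyperplanes, and hence so are the original ones. So this map is a quasi-isometry of negatively curved groups, and its boundary map $b_\rho$ is bijective. Quasi-isometric negatively curved groups $\R^m\rtimes\R$ have proportional real parts of eigenvalues, with multiplicities \cite{Xie}. Hence the weights of $E'_{\rho'}$, composed with $L$, are those of $E_\rho$ multiplied by some $\kappa_\rho>0$.

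Suppose that $\rho$ lies in the span of the other rays. By \eqref{eq_height} for those rays, $\varphi_\rho(x,t)$ is independent of $x$ up to a bounded error. For almost every $\psi$, it is therefore $c_\rho t+o(|t|)$, uniformly in $x$. Comparing Hausdorff dimensions for the quasi-metrics $e^\tau$ and $e^{\tau'}$ gives $d_\rho=c_\rho d'_{\rho'}$, where $d_\rho\alpha_\rho$ is the sum of the weights of $E_\rho$, with multiplicities. This says that $\kappa_\rho=1$.

Each remaining ray is linearly independent of all the others. So we can rescale these rays one at a time, by composing $L$ with an automorphism of $V$. We obtain an isomorphism $V\to V'$ which matches all the weights with their multiplicities. Hence $G\simeq G'$.
\end{proof}

\end{document}
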